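\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\Cs}{C$^\ast$}
\newcommand{\rg}{{\mathrm C}_{\mathrm r}^\ast}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}

\title[A weakly amenable Tarski monster]{A Tarski monster with the complete metric approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a non-amenable, torsion-free, simple group whose proper subgroups are all cyclic and which is weakly amenable with Cowling--Haagerup constant $1$. The group is also bi-exact and has the Haagerup property, and its von Neumann algebra is strongly solid. Thus von Neumann's problem has a negative answer even for groups sharing all these properties with the free groups.
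\end{abstract}
\maketitle

\section{Introduction}
The approximation property (AP) of Haagerup and Kraus \cite{HK} and its bounded version, weak amenability, have strong consequences for operator algebras. Suzuki \cite{Suz} proved that a locally compact group with the AP is exact, and that its reduced crossed products preserve the strong operator approximation property (SOAP). Weak amenability is also a basic hypothesis in the rigidity theory of II$_1$ factors \cite{CS}, \cite{PV}. Much less is known about what these properties say about the group itself. The standard non-amenable examples come from rank one Lie groups, cube complexes and hyperbolic spaces, and they contain non-abelian free subgroups.

Von Neumann's problem asks whether every non-amenable group contains such a subgroup. Olshanskii \cite{Ol80} answered it with a \emph{Tarski monster}, a non-abelian torsion-free group whose proper subgroups are cyclic. There are now many other counterexamples, but to our knowledge none was known to have the AP. Some are not even exact \cite{CG}. Thompson's group $F$, recently shown to be non-amenable \cite{OAI}, is not weakly amenable \cite{Fuj}, and hence neither are the groups of piecewise projective homeomorphisms that contain it. (The term ``weakly amenable'' has an unrelated meaning in \cite{Osi}.)

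In this paper we construct a non-amenable Tarski monster which is weakly amenable with constant $1$, is bi-exact, and has the Haagerup property (Theorem \ref{Thm:main}). It is a direct limit of hyperbolic groups. None of the three properties passes to such limits in general, and the proof has two parts.

The first part runs opposite to the implication ``AP $\Rightarrow$ exactness''. We show that suitable small cancellation quotients of a hyperbolic group are bi-exact \emph{uniformly}, and we use this to carry completely bounded multipliers to the limit with almost no loss of norm. The localization of norms here is modeled on \cite{CTWY}. For classical small cancellation groups, bi-exactness is due to Oyakawa \cite{Oya}.

The second part supplies the multipliers by cubulating every group in the sequence. Extending walls across a new relator by pairing them is Wise's method \cite{Wis}; see \cite{FW} for quotients of cubulated hyperbolic groups, and \cite{AO}, \cite{Osa} for applications to the Haagerup property. That method meets an obstacle in our setting. A wall stabilizer stays a proper subgroup when the wall is extended, while we must force every non-abelian subgroup to become the whole group. So each wall with a non-abelian stabilizer has to be abandoned at some stage. We therefore carry along an infinite supply of wall systems with uniform constants, which can avoid prescribed long elements. The supply is renewed by the Lov\'asz local lemma, as in the construction of aperiodic subshifts \cite{ABT}.

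\section{Preliminaries}
We refer to \cite{BO} for approximation properties and to \cite{BH} for hyperbolic groups.

\subsection{Notations}
Let $\F$ be the free group on a two element set $S$. A \emph{marked group} is a quotient $G$ of $\F$, with its word length $|\cdot|$, word metric $d$, and balls $B(R)$ about the identity $e$. We write $[x,y]$ for a geodesic in the Cayley graph and $(x|y)$ for the Gromov product at $e$. Two marked groups \emph{agree up to radius $\rho$} if words of length at most $\rho$ are equal in one exactly when they are equal in the other. For a finitely supported function $f$ on $\F$, denote by $f_G$ its push-forward to $G$. The regular representation is denoted by $\lambda$.

\subsection{Approximation properties}
The \emph{Schur norm} of a kernel $k$ is the infimum of $\sup_x\|\xi_x\|\sup_y\|\eta_y\|$ over all Hilbert space factorizations $k(x,y)=\langle\xi_x,\eta_y\rangle$. For a function $\varphi$ on a discrete group $G$, the norm $\|\varphi\|_{M_0A}$ is the Schur norm of $\varphi(x^{-1}y)$. The group has the \emph{complete metric approximation property} (CMAP), or is weakly amenable with constant $1$, if there are finitely supported $\varphi_i\to1$ pointwise with $\limsup\|\varphi_i\|_{M_0A}\le1$. This implies the AP.

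The group $G$ has the \emph{Haagerup property} if it has a proper conditionally negative definite function. It is \emph{bi-exact} if it is exact and there is $\mu\colon G\to\Prob(G)$ with
\[\lim_{x\to\infty}\|\mu(sxt)-s\mu(x)\|_1=0\quad\text{for all }s,t\in G.\]

\subsection{Small cancellation}
Let $G$ be a hyperbolic marked group, with $\delta$-slim triangles. For a bi-infinite quasi-geodesic $\Lambda$, let $\pi_\Lambda$ be a nearest point projection, and let $d_\Lambda(A,A')$ be the diameter of $\pi_\Lambda(A\cup A')$. We use the following standard facts, in which the errors depend only on $\delta$ and the quasi-geodesic constants. The set $\pi_\Lambda([x,y])$ lies within bounded distance of the part of $\Lambda$ between $\pi_\Lambda x$ and $\pi_\Lambda y$. If $d_\Lambda(x,y)$ is large, then $[x,y]$ is at bounded Hausdorff distance from
\[[x,\pi_\Lambda x]\cup[\pi_\Lambda x,\pi_\Lambda y]\cup[\pi_\Lambda y,y],\]
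and the three lengths add up to $d(x,y)$ with bounded error. We then say that $[x,y]$ \emph{follows} $\Lambda$ along the middle part.

We need the Greendlinger lemma over hyperbolic groups.

\begin{Thm}[\cite{Ol93}; \cite{OOS}, Lemma 4.6]\label{Thm:Green}
There is $\eps>0$ such that for each $0<\theta\le0.01$ there is $\rho$ with the following property. Let $\mathcal R$ be a finite set of geodesic words of length at least $\rho$, closed under inverses and cyclic shifts. Suppose that $|U|<\theta|UV|$ whenever $UV,U'V'\in\mathcal R$ and there are $Y,Z\in B(\eps)$ with $U'=YUZ$ and $YUVY^{-1}\ne U'V'$ in $G$. Let $K$ be the normal closure of $\mathcal R$. Then $G/K$ is hyperbolic. Moreover every geodesic $[x,kx]$ with $e\neq k\in K$ passes within $\eps$ of both ends of a path labeled by a subword $U$ of some $T\in\mathcal R$ with $|U|>(1-23\theta)|T|$.
\end{Thm}

\subsection{Walls}
A \emph{wall} $W$ of $G$ is a partition of $G$ into two non-empty sets. It \emph{cuts} an edge of the Cayley graph if it separates its ends. Let $\partial W$ be the set of ends of the edges it cuts. A \emph{wall system} is a $G$-set $\W$ with an equivariant map to the set of walls, together with a weight $w>0$. Thus repetitions are allowed. Put
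\[d_\W(x,y):=w\cdot\#\{W\in\W: W\text{ separates }x\text{ and }y\}.\]
When finite, this is an invariant conditionally negative definite kernel.

\begin{Def}
Let $\kappa\ge1$. The system $\W$ is \emph{$\kappa$-regular} if every $\partial W$ is $\kappa$-quasiconvex and
\[\max\{\sqrt d,\ d/\kappa\}\le d_\W\le d.\]
It \emph{avoids} $g\in G$ if no $\partial W$ contains a pair of the form $x,xg$.

The group $G$ is \emph{flexible} if there are $\kappa,D_1,D_2,\dots$ such that any finitely many elements $g_1,\dots,g_n$ with $|g_i|\ge D_i$ are all avoided by some $\kappa$-regular wall system.
\end{Def}

The walls dual to the edges of the Cayley tree show that $\F$ is flexible.

\begin{Thm}\label{Thm:cube}
A hyperbolic group with a $\kappa$-regular wall system has the CMAP and virtually embeds in a right-angled Artin group. In particular it is residually finite.
\end{Thm}
\begin{proof}
Each edge is cut by finitely many walls. Hence there are finitely many orbits of walls, and the stabilizer of $W$ is cofinite on $\partial W$, so is quasiconvex. Discard repetitions. The action on the dual CAT(0) cube complex is then cocompact \cite{Sag}, \cite{HW}, and it is proper because $d_\W\ge d/\kappa$. A group acting properly on a finite dimensional CAT(0) cube complex has the CMAP \cite{GH}, \cite{Miz}. The second assertion is Agol's theorem \cite{Ago}.
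\end{proof}

\section{Main Theorems}

\subsection{Transferring multipliers}
The following is a quantitative form of bi-exactness.

\begin{Def}
Let $R\le\ell$. An \emph{$(R,\eps,\ell)$-compass} on a marked group $G$ is a map $\mu\colon G\to\Prob(B(\ell))$ such that
\[\|\mu(sxt)-s\mu(x)\|_1\le\eps\quad\text{for all }s,t\in B(R)\text{ and }|x|\ge\ell.\]
\end{Def}

\begin{Lem}\label{Lem:transfer}
Let $G,G'$ agree up to radius $2\ell$. Suppose that $G'$ is infinite and has an $(R,\eps,\ell)$-compass. Then for every $f$ supported in $B(R)\subset\F$,
\[\|f_{G'}\|_{M_0A}\le\|f_G\|_{M_0A}+\eps\|f\|_1,\qquad
\|\lambda(f_{G'})\|\le\|\lambda(f_G)\|+\eps\|f\|_1.\]
\end{Lem}
\begin{proof}
Take $z_n\to\infty$ in $G'$, and let $m_x$ be the limit of $x\mu(x^{-1}z_n)$ along a free ultrafilter. Then $m_x\in\Prob(xB(\ell))$, and $\|m_x-m_y\|_1\le\eps$ when $d(x,y)\le R$. So the kernel $k(x,y):=\sum_z m_x(z)^{1/2}m_y(z)^{1/2}$ satisfies $|1-k(x,y)|\le\eps$ for such pairs. Let $\sigma$ be the natural bijection from the $2\ell$-ball of $G'$ to that of $G$. Then
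\[k(x,y)f_{G'}(x^{-1}y)=\sum_z m_x(z)^{1/2}m_y(z)^{1/2}f_G\bigl(\sigma(z^{-1}x)^{-1}\sigma(z^{-1}y)\bigr).\]
Given a factorization $(\xi,\eta)$ for $f_G$, the vectors $\sum_z m_x(z)^{1/2}\delta_z\otimes\xi_{\sigma(z^{-1}x)}$ and their analogues for $\eta$ factorize the left side. Hence its Schur norm is at most $\|f_G\|_{M_0A}$. The isometry $\delta_x\mapsto\sum_z m_x(z)^{1/2}\delta_z\otimes\delta_{\sigma(z^{-1}x)}$ shows that its operator norm is at most $\|\lambda(f_G)\|$.

The remainder $(1-k(x,y))f_{G'}(x^{-1}y)$ is a sum over $s\in B(R)$ of kernels supported on $\{y=xs\}$ and bounded by $\eps|f_{G'}(s)|$. So both its norms are at most $\eps\|f\|_1$.
\end{proof}

A compass can also be transferred to a quotient without increasing its radius.

\begin{Lem}\label{Lem:persist}
Let $q\colon G\to\bar G$ be a quotient map of marked groups which agree up to radius $7\ell'$, where $\ell'\ge\ell$. If $G$ has an $(R,\eps,\ell)$-compass $\mu$ and $\bar G$ has an $(R,\eta,\ell')$-compass $\nu$, then $\bar G$ has an $(R,\eps+2\eta,\ell)$-compass.
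\end{Lem}
\begin{proof}
Choose a length preserving section $\sigma$ of $q$. For $x,a,b\in\bar G$, the element $h(x,a,b):=\sigma(a)\sigma(a^{-1}xb)\sigma(b)^{-1}$ is a lift of $x$. Put
\[\bar\mu(x):=\sum_{a,b}\nu(x)(a)\,\nu(x^{-1})(b)\,q_\ast\mu(h(x,a,b)).\]
For $s,t\in B(R)$ and $a,b\in B(\ell')$ we have
\[h(sxt,sa,t^{-1}b)=\sigma(s)h(x,a,b)\sigma(t).\]
Since $|h(x,a,b)|\ge|x|$, this gives the error $\eps+2\eta$ when $|x|\ge\ell'$. If $|y|\le3\ell'$, then $|h(y,a,b)|\le7\ell'$, so $h(y,a,b)=\sigma(y)$ and $\bar\mu(y)=q_\ast\mu(\sigma(y))$. This gives the error $\eps$ when $\ell\le|x|<\ell'$.
\end{proof}

\subsection{Adding one relator}\label{Sec:relator}
In this subsection and the next, fix a torsion-free hyperbolic marked group $G$, a non-abelian subgroup $H$, and $s_0\in S$. Choose $a,b\in H\setminus\{e\}$ such that no non-trivial power of $a$ is conjugate in $G$ to a power of $b$ (see \cite{Ol93}, Section 3). Put
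\[r:=s_0\,a^{N+1}b^{N+1}a^{N+2}b^{N+2}\cdots a^{2N}b^{2N}.\]
Let $K$ be the normal closure of $r$ and let $\bar G:=G/K$, with quotient map $x\mapsto\bar x$. Note that $\bar s_0\in\bar H$. We always take $N$ large. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$, and are uniform in all points, lines and walls involved.

Let $T$ be a shortest word representing a conjugate of $r$, and put $L:=|T|$. Let $\Lambda_0$ be a path labeled by $\cdots TTT\cdots$ which $r$ translates by one period. It is an $L$-local geodesic. Its translates $\Lambda=g\Lambda_0$ are called \emph{lines}, and we put $r_\Lambda:=grg^{-1}$. We choose the projections $\pi_\Lambda$ equivariantly, as part (1) below permits.

\begin{Lem}\label{Lem:lines}
We have $L\asymp N^2$, the lines are uniform quasi-geodesics, and the following statements hold.
\begin{enumerate}[\upshape(1)]
\item If $g\notin\langle r\rangle$, then $\pi_{\Lambda_0}(g\Lambda_0)$ has diameter $o(L)$.
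\item For distinct lines $\Lambda,\Lambda'$ and $z\in G$, one of $d_\Lambda(z,\Lambda')$, $d_{\Lambda'}(z,\Lambda)$ is $o(L)$.
\item If $e\ne k\in K$ and $x\in G$, then $d_\Lambda(x,kx)\ge L-o(L)$ for some line $\Lambda$.
\item If $d_\Lambda(x,y)\ge L/2$, then for a suitable sign
\[d(x,r_\Lambda^{\pm1}y)\le d(x,y)-d_\Lambda(x,y)+|L-d_\Lambda(x,y)|+O(1).\]
\item The group $\bar G$ is torsion-free and hyperbolic, and it agrees with $G$ up to radius $L/3$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $E_a,E_b$ be the maximal cyclic subgroups containing $a,b$. They intersect trivially, and any two distinct members of $G/E_a\sqcup G/E_b$ stay close only along a set of bounded diameter. Let $P$ be the $r$-invariant path spelled by the defining product of $r$, using fixed words for $a,b$. Its syllables $a^i$, $b^i$ run along such cosets. By the local-to-global principle, $P$ is a uniform quasi-geodesic. Hence $L\asymp N^2$, the line $\Lambda_0$ is a uniform quasi-geodesic, and it lies at Hausdorff distance $O(1)$ from $P$.

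(1): Suppose that $P$ and $gP$ stay $O(1)$-close for a length $CN$, with $C$ a large constant. Away from its ends, this stretch runs along the same sequence of cosets in both paths. Choose there an $a$-syllable which is adjacent to the letter $s_0$ in neither path. Each of its ends is the unique common point of two consecutive cosets. So $g$ maps the ends of a syllable $a^i$ of $P$ to the ends of a syllable $a^j$ of $P$. Then $a^i=a^{\pm j}$. Thus $i=j$, the direction is preserved, and $g\in\langle r\rangle$.

(2): If $d_\Lambda(z,\Lambda')$ exceeds the bound in (1) by a large constant, then $[z,\pi_{\Lambda'}z]$ passes near $\Lambda$. All its points project near $\pi_{\Lambda'}z$. So $d_{\Lambda'}(z,\Lambda)=o(L)$ by (1).

(3): By (1), Theorem \ref{Thm:Green} applies to the cyclic shifts of $T^{\pm1}$ with $\theta=o(1)$.

(4): Choose the sign so that $r_\Lambda^{\pm1}$ moves $\pi_\Lambda y$ towards $\pi_\Lambda x$, and use the decomposition of $[x,y]$ into three parts.

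(5): In view of Theorem \ref{Thm:Green} and (3), only torsion-freeness remains. Let $g$ be shortest among the lifts of the conjugates of a non-trivial torsion element. The path $Q$ labeled by the powers of a geodesic word for $g$ is a uniform quasi-geodesic. By (3), it follows a line $\Lambda$ for a length $L-o(L)$. If $|g|\ge0.6L$, then (4) shortens a cyclic shift of $g$ modulo $K$. Otherwise $g\Lambda$ follows $\Lambda$ for a length $0.3L$, so $g\in\langle r_\Lambda\rangle\subset K$. Both cases are impossible.
\end{proof}

Call $y\in G$ \emph{$M$-short} if $|y|\le|\bar y|+M$. For fixed $M$, Lemma \ref{Lem:lines} (4) gives
\begin{equation}\label{eq:half}
d_\Lambda(e,y)\le L/2+O(1)\quad\text{for all $M$-short $y$ and all lines $\Lambda$.}
\end{equation}
The next lemma says that the short lifts of an element leave $e$ in at most two directions.

\begin{Lem}\label{Lem:two}
Fix $M$ and $D$. For large $N$, no coset of $K$ contains three distinct $M$-short elements whose pairwise Gromov products are at most $D$.
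\end{Lem}
\begin{proof}
Let $y_1,y_2,y_3$ be such elements. For each pair, take a line $\Lambda=\Lambda_{ij}$ with $d_\Lambda(y_i,y_j)\ge L-o(L)$. By \eqref{eq:half}, the points $\pi_\Lambda y_i$ and $\pi_\Lambda y_j$ lie on opposite sides of $\pi_\Lambda e$, at distance at least $L/2-o(L)$ from it. Both $[e,y_i]$ and $[e,y_j]$ pass near $\pi_\Lambda e$, so $|\pi_\Lambda e|\le D+O(1)$. Hence the initial part of $[e,y_i]$ of length $L/3$ stays $O(1)$-close to $\Lambda_{ij}$. By Lemma \ref{Lem:lines} (1), the three lines coincide. But three points of a line cannot lie pairwise on opposite sides of $\pi_\Lambda e$.
\end{proof}

\begin{Prop}\label{Prop:compass}
For any $R\in\mathbb N$ and $\eps>0$, there is $\ell$ such that $\bar G$ has an $(R,\eps,\ell)$-compass for all large $N$.
\end{Prop}
\begin{proof}
We adapt the averaging argument of \cite{BO}, Section 5.3. Fix an integer $m>\delta+2R$, and let $N$ be so large that Lemma \ref{Lem:two} holds for $M=4m$, $D=10m$. For $x\in\bar G$ with $|x|\ge5m$ and $0\le k\le m$, let $F(x,k)\subset G$ be the set of vertices $\gamma(3m)$, where $\gamma$ is a geodesic from $B(k)$ to $yB(k)$ and $y$ is a $4k$-short lift of $x$. These sets are non-empty, increase with $k$, and lie in $B(4m)$.

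Suppose $|x|\ge10m$. By Lemma \ref{Lem:two}, there are lifts $y_1,y_2$, possibly equal, such that each $4m$-short lift $y$ has $(y|y_i)\ge10m$ for some $i$. Let $\gamma$ join $u\in B(m)$ to $v\in yB(m)$. Since $|\gamma(3m)|\ge2m$, the point $\gamma(3m)$ is $\delta$-close to $[e,v]$. Every point of $[v,y_i]$ has length at least $(v|y_i)\ge9m$. So $\gamma(3m)$ is $2\delta$-close to $[e,y_i]$. Therefore $|F(x,m)|\le Cm$, where $C$ depends only on $G$.

Let $s,t\in B(R)\subset G$. If $y$ is $4k$-short, then $syt$ is $4(k+R)$-short. It follows that
\[F(x,k-R)\subset s^{-1}F(\bar sx\bar t,k)\subset F(x,k+R)\quad\text{for }R\le k\le m-R.\]
So the $\ell^1$-distance between the uniform measures on $F(\bar sx\bar t,k)$ and $sF(x,k)$ is at most $2\log(|F(x,k+R)|/|F(x,k-R)|)$. Let $\mu(x)$ be the image in $\bar G$ of the average of the uniform measures on $F(x,k)$ over these $k$. Put $\mu(x):=\delta_e$ for $|x|<5m$. The logarithms telescope, giving
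\[\|\mu(\bar sx\bar t)-\bar s\mu(x)\|_1\le\frac{4R\log(Cm)}{m-2R+1}\quad\text{for }|x|\ge10m.\]
Choose $m$ so that the right side is at most $\eps$, and put $\ell:=10m$.
\end{proof}

\begin{Lem}\label{Lem:cent}
Fix $e\ne g\in G$. For large $N$, the centralizer of $\bar g$ in $\bar G$ is the image of the centralizer of $g$.
\end{Lem}
\begin{proof}
Let $Z$ be the set of $z\in G$ with $|z|\le|g^nz|$ for all $n\in\mathbb Z$. It does not accumulate at the two fixed points of $g$ in $\partial G$, and no other boundary point is fixed by $g$ or $g^2$. By compactness, the products $(g^iz|g^jz)$ with $z\in Z$ and $0\le i<j\le2$ are bounded.

Take an element commuting with $\bar g$. After multiplying it by a power of $\bar g$, we may assume that it has a $0$-short lift $z\in Z$. The elements $z$, $gzg^{-1}$, $g^2zg^{-2}$ are $4|g|$-short lifts of $\bar z$ with bounded Gromov products. By Lemma \ref{Lem:two}, two of them coincide. Thus $z$ commutes with $g^2$, and hence with $g$.
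\end{proof}

\subsection{Extending walls}
We will choose the way of pairing walls by the following lemma.

\begin{Lem}\label{Lem:LLL}
Let $Q$ be a residually finite group and let $I$ be a finite set of positive integers. For $i\in I$, let $F_i\subset Q$ have $20i$ elements and let $p_i\colon F_i\to\{0,1\}$. Then there is a map $\omega\colon Q\to\{0,1\}$ with finitely many left translates, none of which extends any $p_i$.
\end{Lem}
\begin{proof}
Pass to a finite quotient into which every $F_i$ injects, and choose $\omega$ on it uniformly at random. The event that a given translate extends $p_i$ has probability $2^{-20i}$. It shares a coordinate with at most $400ij$ events of type $j$. We have
\[2^{-10i}\prod_{j\ge1}(1-2^{-10j})^{400ij}\ge2^{-10i}\Bigl(1-\sum_{j\ge1}20j\,2^{-10j}\Bigr)^{20i}\ge2^{-20i}.\]
So the local lemma (\cite{AS}, Lemma 5.1.1) applies with the weights $2^{-10i}$.
\end{proof}

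\begin{Prop}\label{Prop:flex}
If $G$ is flexible, then so is $\bar G$ for all large $N$.
\end{Prop}
\begin{proof}
Let $\kappa,D_1,D_2,\dots$ be the constants of $G$. In a $\kappa$-regular system each edge is cut by walls of total weight at most $1$. So the walls whose boundary meets a ball of bounded radius have bounded total weight. A wall separating $z\in[x,y]$ from both $x$ and $y$ has its boundary $\kappa$-close to $z$. Hence
\begin{equation}\label{eq:add}
d_\W(x,y)=d_\W(x,z)+d_\W(z,y)+O(1)\quad\text{for }z\in[x,y].
\end{equation}

\smallskip\noindent\emph{Step 1: Coordinates on the lines.}
If $\pi_{\Lambda_0}(\partial W)$ has large diameter, then by quasiconvexity a long subpath of $P$ lies within distance $C$ of $\partial W$, where $C$ is independent of $N$. Put $n_0:=2|B(C)|^2$. Fix $p$ so that the elements of
\[B(C)a^pB(C)\cup B(C)b^pB(C)\]
are longer than $D_1,\dots,D_{n_0}$. From now on we consider only $\kappa$-regular systems $\W$ avoiding these elements, and all estimates are uniform in $\W$. For $N>p$, every sufficiently long subpath of $P$ contains a subpath labeled by $a^p$ or $b^p$. Therefore
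\begin{equation}\label{eq:bounded}
\operatorname{diam}\pi_\Lambda(\partial W)=O(1)\quad\text{for all $W\in\W$ and all lines $\Lambda$.}
\end{equation}
We replace each wall by two copies of half the weight.

Say that $W$ \emph{crosses} $\Lambda$ if it cuts an odd number of its edges. Enumerate the walls crossing $\Lambda_0$ as $(W_i)_{i\in\mathbb Z}$, in the order of the first edges they cut, breaking ties $r$-equivariantly. Because of the doubling, $rW_i=W_{i+2m}$ for an integer $m$. For $x\in G$, put $t_{\Lambda_0}(x):=i/m$, where $W_i$ is the last wall whose first edge precedes $\pi_{\Lambda_0}x$. Transport the enumeration and the coordinate $t$ to every line, and put
\[\tau_\Lambda(x,y):=|t_\Lambda(x)-t_\Lambda(y)|.\]
By \eqref{eq:bounded},
\begin{equation}\label{eq:tau}
wm\,\tau_\Lambda(x,y)=d_\W(\pi_\Lambda x,\pi_\Lambda y)+O(1).
\end{equation}
Since $r_\Lambda$ adds $2$ to $t_\Lambda$, we get $L/\kappa-O(1)\le2wm\le L+O(1)$. Consequently $m\to\infty$, the coordinate equals $i/m+o(1)$ on $\partial W_i$, and $\tau_\Lambda=o(1)$ is equivalent to $d_\Lambda=o(L)$. Also $d_\Lambda\ge L-o(L)$ implies $\tau_\Lambda\ge2-o(1)$.

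Call a pair $(x,y)$ \emph{reduced} if $\tau_\Lambda(x,y)\le2-1/(2\kappa)$ for all lines. If $d(x,y)=d(\bar x,\bar y)$, then $(x,y)$ is reduced. Indeed, by \eqref{eq:half} the complementary part of a period has length at least $L/2-O(1)$, and we apply \eqref{eq:tau} to that part. If instead $y$ minimizes $d_\W(x,\cdot)$ on $Ky$, then
\begin{equation}\label{eq:one}
\tau_\Lambda(x,y)\le1+o(1)\quad\text{for all lines }\Lambda.
\end{equation}
Indeed, when $\tau:=\tau_\Lambda(x,y)\ge1$, \eqref{eq:add} and \eqref{eq:tau} give, for a suitable sign,
\[d_\W(x,r_\Lambda^{\pm1}y)\le d_\W(x,y)+wm(|2-\tau|-\tau)+O(1).\]

\smallskip\noindent\emph{Step 2: Galleries.}
Let $\omega\colon\bar G\to\{0,1\}$ be any map, and give the line $g\Lambda_0$ the \emph{label} $\omega(\bar g)$. Fix odd integers $c_0=m+O(1)$ and $c_1=0.9m+O(1)$. Partition the walls crossing a line with label $\sigma$ into the \emph{blocks}
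\[\{W_j: j\equiv i\text{ or }i+c_\sigma \pmod{2m}\},\qquad i\text{ even}.\]
Each block consists of two $\langle r_\Lambda\rangle$-orbits. The coordinates of two distinct members differ by at least $0.9-o(1)$. A difference less than $2$ equals $1+o(1)$ for the label $0$, and $1\pm0.1+o(1)$ for the label $1$.

Let $\sim$ be the equivalence relation on $\W$ generated by all blocks. It is $K$-invariant. Equivalent walls are joined by a \emph{gallery}
\[V_0,\Lambda_1,V_1,\dots,\Lambda_n,V_n\qquad(n\ge0),\]
where $V_{j-1}\ne V_j$ lie in one block of $\Lambda_j$, and $\Lambda_j\ne\Lambda_{j+1}$. We claim the following for $x\in\partial V_0$ and $y\in\partial V_n$, uniformly in $n$.
\begin{enumerate}[(a)]
\item We have $d_{\Lambda_j}(x,\partial V_{j-1})=o(L)$ and $d_{\Lambda_j}(y,\partial V_j)=o(L)$ for all $j$.
\item Every line $\Lambda$ outside the gallery has $d_\Lambda(x,y)=o(L)$.
\item There are points $x=y_0,x_1,y_1,\dots,x_n,y_n,x_{n+1}=y$ on $[x,y]$ such that $[x_j,y_j]$ is $O(1)$-close to $\Lambda_j$, and both $y_j$ and $x_{j+1}$ are $o(L)$-close to $\partial V_j$.
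\end{enumerate}

Let $\beta=o(L)$ bound the quantities in Lemma \ref{Lem:lines} (1), (2) and in \eqref{eq:bounded}. We show $d_{\Lambda_j}(x,\partial V_{j-1})\le2\beta$ by induction, the case $j=1$ being clear. Both $\Lambda_j$ and $\Lambda_{j+1}$ meet $\partial V_j$, and the projections of $\partial V_{j-1}$ and $\partial V_j$ to $\Lambda_j$ are a definite fraction of $L$ apart. So the claim for $j$ gives $d_{\Lambda_j}(x,\Lambda_{j+1})>\beta$. Hence $d_{\Lambda_{j+1}}(x,\Lambda_j)\le\beta$, and the claim for $j+1$ follows. By symmetry we obtain (a).

For (b), note that by (a), for each $j$ one of $d_{\Lambda_j}(x,\Lambda)$, $d_{\Lambda_j}(y,\Lambda)$ exceeds $\beta$. So each term of the sequence $x,\Lambda_1,\dots,\Lambda_n,y$ projects on $\Lambda$ within $\beta$ of $\pi_\Lambda x$ or of $\pi_\Lambda y$. Consecutive terms meet a common $\partial V_j$. Therefore $d_\Lambda(x,y)\le3\beta$. For (c), take $x_j,y_j$ near $\pi_{\Lambda_j}x,\pi_{\Lambda_j}y$ and use (a).

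\smallskip\noindent\emph{Step 3: The new walls.}
A \emph{cluster} is the union of the $K$-translates of a $\sim$-class. We claim:
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item If $V,V'$ lie in one cluster, $x\in\partial V$, $y\in\partial V'$, and $(x,y)$ is reduced, then $V\sim V'$.
\end{enumerate}
Among the $k\in K$ with $kV'\sim V$, choose one minimizing $d(y,ky)$. Suppose $k\ne e$, and take a line with $d_\Lambda(y,ky)\ge L-o(L)$. Then $\tau_\Lambda(x,ky)\ge1/(2\kappa)-o(1)$. By (b), $\Lambda$ occurs in a gallery from $V$ to $kV'$. Hence $r_\Lambda$ preserves the class of $V$. By Lemma \ref{Lem:lines} (4), one of $r_\Lambda^{\pm1}k$ contradicts the minimality. This proves (d).

Taking $x=y$ in (d) and using (a), we see that distinct walls of a cluster $\mathcal C$ have disjoint boundaries. The edges cut by them form a $K$-invariant set which every closed path meets an even number of times. The parity of this number for a path from $x$ to $kx$ is independent of $x$, and defines a homomorphism $K\to\mathbb Z/2$. Its value at $r_\Lambda$ is the parity of the number of $\langle r_\Lambda\rangle$-orbits of walls of $\mathcal C$ crossing $\Lambda$. These walls form a union of blocks, so the homomorphism vanishes.

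Thus $\mathcal C$ defines a wall of $\bar G$, whose boundary is the image of $\bigcup_{V\in\mathcal C}\partial V$. It separates $\bar x$ and $\bar y$ exactly when an odd number of members of $\mathcal C$ separate $x$ and $y$. Let $d_\omega(\bar x,\bar y)$ be $w$ times the number of such clusters.

\smallskip\noindent\emph{Step 4: Regularity.}
A geodesic of $\bar G$ with ends on the boundary of a new wall lifts to a geodesic whose ends form a reduced pair. By (d), (c) and \eqref{eq:half}, it stays within $2L$ of that boundary. So the new walls are $2L$-quasiconvex. Clearly $d_\omega\le d$.

For the lower bound, choose lifts $x,y$ of $\bar x,\bar y$ minimizing $d_\W(x,y)$. Let $\mathcal S$ be the set of walls separating $x$ and $y$. Call $V\in\mathcal S$ \emph{bad} if its cluster contains another $V'\in\mathcal S$. In that case take points $u\in\partial V$ and $v\in\partial V'$ on $[x,y]$. For every line, their coordinates lie within $o(1)$ of the interval $J_\Lambda$ between $t_\Lambda(x)$ and $t_\Lambda(y)$. By \eqref{eq:one} and (d), there is a gallery from $V$ to $V'$. Its first line $\Lambda$ is crossed by $V$, and $\tau_\Lambda(u,v)\ge0.9-o(1)$ by (a). So $|J_\Lambda|\ge0.8$, and the coordinate of $V$ is within $0.1+o(1)$ of an end of $J_\Lambda$. Thus each line with $|J_\Lambda|\ge0.8$ accounts for at most $m/4$ bad walls.

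Each such line is also crossed by at least $m/2$ walls whose coordinates lie in $J_\Lambda$, at distance at least $0.1$ from its ends. By \eqref{eq:bounded}, these walls belong to $\mathcal S$. Around a point where one of them cuts $[x,y]$, the geodesic follows $\Lambda$ for a definite fraction of $L$ in both directions. By Lemma \ref{Lem:lines} (1), no wall is counted in this way for two lines. Hence at most half of $\mathcal S$ is bad, and
\[d_\omega(\bar x,\bar y)\ge\tfrac12d_\W(x,y)\ge d(x,y)/(2\kappa).\]
If there is a bad wall, then $d(x,y)$ is at least a definite fraction of $L$, so the right side exceeds $\sqrt{d(x,y)}$. Otherwise $d_\omega(\bar x,\bar y)=d_\W(x,y)\ge\sqrt{d(x,y)}$. As $d(x,y)\ge d(\bar x,\bar y)$, we obtain $d_\omega\ge\max\{\sqrt d,d/(2\kappa)\}$ on $\bar G$.

Now suppose that $\omega$ has a finite orbit $\Omega$ under left translations. The clusters of all members of $\Omega$, taken with weight $w/|\Omega|$, form a $2L$-regular wall system $\bar\W$ of $\bar G$. Taking $\omega$ constant, we deduce from Theorem \ref{Thm:cube} that $\bar G$ is residually finite.

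\smallskip\noindent\emph{Step 5: Avoidance.}
Now fix $N$. Let $\bar g_1,\dots,\bar g_h\in\bar G$ satisfy $|\bar g_i|\ge\bar D_i$, where $\bar D_i$ is specified below. Choose $0$-short lifts $g_i$ and geodesics $[e,g_i]$. Call a line \emph{$i$-long} if $d_\Lambda(e,g_i)\ge L/(3\kappa)$. Let $F_i'$ be the set of $\bar g$ such that $g\Lambda_0$ is $i$-long for some lift $g$. Put $I:=\{i:|F'_i|\ge20i\}$. None of this depends on $\W$.

Let $i\notin I$. The geodesic $[e,g_i]$ maps isometrically to $\bar G$, while the image of a line has diameter at most $L$. So its points within distance $L$ of an end or of an $i$-long line are covered by $20i+1$ segments of length at most $3L$. Let $[u_i,v_i]$ be a longest segment avoiding these points. Put $B':=B(\kappa+2\delta)\subset G$. Reserve for each positive integer $i$ its own $|B'|^2$ indices $j>n_0$. We choose $\bar D_i$, depending only on $i$, $L$ and the constants of $G$, so large that all elements of $B'u_i^{-1}v_iB'$ are longer than the corresponding numbers $D_j$. By flexibility, there is a system $\W$ as in Step 1 which also avoids $B'u_i^{-1}v_iB'$ for every $i\notin I$.

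Let $i\in I$. Choose $F_i\subset F'_i$ with $20i$ elements, and for each of them a corresponding $i$-long line $\Lambda$. Let $p_i$ take the value $0$ at that element if $|\tau_\Lambda(e,g_i)-1|<0.05$, and the value $1$ otherwise. Take $\omega$ from Lemma \ref{Lem:LLL}, and form $\bar\W$ from $\W$ and $\omega$.

Suppose that $\bar\W$ does not avoid $\bar g_i$. Then, for some translate $\omega'$ of $\omega$, the points $e$ and $g_i$ lie on the boundaries of two walls of one cluster. By (d), these walls are joined by a gallery. By (a), (b) and \eqref{eq:tau}, the lines of this gallery are exactly the $i$-long lines.

If $i\in I$, then (a) and the description of the blocks show that $\omega'$ extends $p_i$, a contradiction. If $i\notin I$, then none of the points in (c) lies on $[u_i,v_i]$, and no $[x_j,y_j]$ meets it. Hence $[u_i,v_i]$ lies in some $[y_j,x_{j+1}]$, at distance at least $L-O(1)$ from its ends. These ends are $o(L)$-close to $\partial V_j$. By slimness of quadrangles and quasiconvexity, $u_i$ and $v_i$ are $(\kappa+2\delta)$-close to $\partial V_j$. This contradicts the choice of $\W$.

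Thus $\bar G$ is flexible with the constants $2L,\bar D_1,\bar D_2,\dots$.
\end{proof}

\subsection{The limit group}
We can now prove the main result.

\begin{Thm}\label{Thm:main}
There is a two-generated, torsion-free, simple, non-amenable group $\Gamma$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item Every proper subgroup of $\Gamma$ is cyclic.
\item $\Gamma$ has the CMAP. In particular it has the AP.
\item $\Gamma$ has the Haagerup property.
\item $\Gamma$ is bi-exact.
\end{enumerate}
\end{Thm}
\begin{proof}
Enumerate $\F\times\F\times S$ as $(u_k,v_k,s_k)_{k\ge0}$ and put $\eps_k:=10^{-k-1}$. We construct successive quotients $\F=G_0\to G_1\to\cdots$, all non-abelian, torsion-free, hyperbolic and flexible.

Suppose that $G_k$ is given. By Theorem \ref{Thm:cube}, there is a finitely supported function $f_k$ on $\F$ such that $(f_k)_{G_k}$ has $M_0A$-norm at most $1+\eps_k$ and is $\eps_k$-close to $1$ on $B(k)$. Take an integer $R_k>k$ such that $f_k$ is supported in $B(R_k)$. Put $\eta_k:=\eps_k/(1+\|f_k\|_1)$.

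Let $H:=\langle u_k,v_k\rangle\subset G_k$ if this subgroup is non-abelian, and $H:=G_k$ otherwise. Apply Section \ref{Sec:relator} to $G_k$, $H$ and $s_k$. Let $\ell_k$ be given by Proposition \ref{Prop:compass} for $(R_k,\eta_k/2)$. Enlarging it, we assume $\ell_k\ge2\ell_{k-1}$ when $k\ge1$. Since $\ell_k$ does not depend on $N$, we can choose $N$ so large that $G_{k+1}:=\bar G$ satisfies the following conditions.
\begin{enumerate}[(i)]
\item It is torsion-free, hyperbolic and flexible, and agrees with $G_k$ up to radius $2\ell_k$. In particular it is non-abelian.
\item For each $j\le k$, it has an $(R_j,\eta,\ell_j)$-compass with some $\eta<\eta_j$.
\item For $e\ne g\in B(k)\subset G_k$, the centralizer of $g$ maps onto the centralizer of its image.
\end{enumerate}
Here (i) follows from Lemma \ref{Lem:lines} and Proposition \ref{Prop:flex}, and (iii) from Lemma \ref{Lem:cent}. For $j=k$, condition (ii) holds by the choice of $\ell_k$. For $j<k$, it follows from the same condition on $G_k$, Lemma \ref{Lem:persist}, and Proposition \ref{Prop:compass} with a sufficiently small error.

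Let $\Gamma$ be the direct limit. It is torsion-free and agrees with $G_k$ up to radius $2\ell_k$. In particular it is non-trivial, hence infinite. Taking pointwise limits along a free ultrafilter in (ii), we obtain an $(R_k,\eta_k,\ell_k)$-compass $\mu_k$ on $\Gamma$ for every $k$.

Let $f$ be the uniform probability measure on $S^{\pm1}$. By Kesten's formula and Lemma \ref{Lem:transfer} for $G_0$ and $\Gamma$, we have $\|\lambda(f_\Gamma)\|\le\sqrt3/2+0.1<1$. So $\Gamma$ is non-amenable.

(1): Two words which do not commute in $\Gamma$ commute in no $G_k$. By construction, the subgroup of $\Gamma$ which they generate contains $S$. Thus every proper subgroup is abelian. Centralizers of non-trivial elements of $G_k$ are cyclic, and any commutation relation of $\Gamma$ holds at some finite stage. By (iii), centralizers of non-trivial elements of $\Gamma$ are cyclic too. This proves (1). A non-trivial proper normal subgroup would be infinite cyclic, and its centralizer would be a cyclic subgroup of index at most two. As $\Gamma$ is non-amenable, it is simple.

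(2): Lemma \ref{Lem:transfer} for $G_k$ and $\Gamma$ gives $\|(f_k)_\Gamma\|_{M_0A}\le1+2\eps_k$. The functions $(f_k)_\Gamma$ are finitely supported and converge to $1$ pointwise.

(3): Choose a regular wall system $\W_k$ of each $G_k$. For a word $g$, let $\psi(g)$ be the limit of $d_{\W_k}(e,g)$ along the ultrafilter. This defines a conditionally negative definite function on $\Gamma$ with $\sqrt{|g|}\le\psi(g)\le|g|$.

(4): By (2), $\Gamma$ is exact \cite{HK}. Let $j(x)$ be the number of $k$ with $\ell_k\le|x|$. Put $\mu(x):=j(x)^{-1}\sum_{k<j(x)}\mu_k(x)$, or $\mu(x):=\delta_e$ if $j(x)=0$. Fix $s,t\in B(R)$. For large $|x|$ we have $|j(sxt)-j(x)|\le1$, and hence
\[\|\mu(sxt)-s\mu(x)\|_1\le\frac{2+2R+\sum_k\eta_k}{j(x)}.\]
The right side tends to $0$ as $x\to\infty$.
\end{proof}

Recall that a II$_1$ factor is \emph{strongly solid} if the normalizer of each diffuse amenable subalgebra generates an amenable algebra. A separable \Cs-algebra is \emph{MF} if it embeds in $\prod_nM_{d_n}/\bigoplus_nM_{d_n}$ for some sequence $(d_n)$.

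\begin{Cor}\label{Cor:algebras}
The Tarski monster $\Gamma$ constructed above has the following properties.
\begin{enumerate}[\upshape(1)]
\item The algebra $\rg(\Gamma)$ is non-nuclear, is MF, and has the completely contractive approximation property. Reduced crossed products by $\Gamma$ preserve the SOAP.
\item The algebra $L(\Gamma)$ is a non-amenable strongly solid {\upshape II}$_1$ factor.
\item For every free ergodic probability measure preserving action $\Gamma\curvearrowright X$, the algebra $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy.
\end{enumerate}
\end{Cor}
\begin{proof}
(1): Apart from the MF property, this follows from non-amenability and the CMAP; see \cite{BO} and \cite{Suz}. Both $\Gamma$ and $G_{k+1}$ have $(R_k,\eta_k,\ell_k)$-compasses. Applying Lemma \ref{Lem:transfer} in both directions, we get
\[\lim_k\|\lambda(f_{G_k})\|=\|\lambda(f_\Gamma)\|\quad\text{for all }f\in\mathbb C[\F].\]
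Magee and Thomas \cite{MT} proved that a finitely generated group which virtually embeds in a right-angled Artin group has a sequence of finite dimensional unitary representations whose norms on the group ring converge to the reduced norm. By Theorem \ref{Thm:cube}, this applies to each $G_k$. A diagonal argument gives finite dimensional unitary representations $\pi_n$ of $\F$ with $\|\pi_n(f)\|\to\|\lambda(f_\Gamma)\|$ for all $f$. These define the required embedding.

(2), (3): A finitely generated infinite simple group has infinite non-trivial conjugacy classes, so $L(\Gamma)$ is a factor. Strong solidity and uniqueness of the Cartan subalgebra hold for every non-amenable, weakly amenable, bi-exact group \cite{CS}, \cite{PV}.
\end{proof}

\begin{Rem}
Each relator is chosen after the multipliers of the previous stage, and is much longer than their supports. The method therefore gives no finitely presented example, and it does not decide whether free Burnside groups of large exponent are weakly amenable.
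\end{Rem}

\end{document}
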